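\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\numberwithin{equation}{section}

\newcommand{\vep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\WF}{\operatorname{WF}_{A}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}

\begin{document}

\title[The Archimedean property for one width]{On the Archimedean property of surfaces for slabs of one fixed width}
\author{Claude}
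\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Archimedes, the area of a round sphere between two parallel planes that meet it depends only on the distance between the planes. Ghomi asked whether a single value $h$ of this distance is enough to recognize the sphere. We show that the answer is yes for every $h$ smaller than the diameter, both for arbitrary convex surfaces and for smooth closed connected surfaces. If the surface is smooth and all its widths exceed $h$, the area may even be allowed to depend on the direction of the planes. When area is replaced by an arbitrary measure on a convex surface of class $C^2$, this weaker property characterizes ellipsoids with their equilibrium measures. The proofs continue the projections of the measure periodically past the ends of their supports and study the singularities of the resulting time-periodic wave.
\end{abstract}

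\maketitle

\section{Introduction}
Let $S\subset\R^3$ be a compact connected set and let $K$ be its convex hull. We are interested in two kinds of sets. A \emph{convex surface} is the boundary of a compact convex set with non-empty interior; no regularity is assumed. A \emph{smooth closed surface} is a compact connected embedded $C^\infty$ surface without boundary, of any genus. For $u\in\Sp$, put
\[
p(u)=\max_{x\in S}x\cdot u,\qquad I_u=(-p(-u),p(u)),\qquad w(u)=p(u)+p(-u).
\]
Thus $w(u)$ is the width of $S$ in the direction $u$, and $\max w=\diam S$.

Fix $h>0$. A slab $\{x:t\leq x\cdot u\leq t+h\}$ is called \emph{admissible} if both of its boundary planes meet $S$. As $S$ is connected, this means that $t$ and $t+h$ belong to the closure of $I_u$. Archimedes proved that a sphere of radius $R$ has area $2\pi Rh$ in every admissible slab. Equivalently, the image of its area measure under $x\mapsto x\cdot u$ is a multiple of Lebesgue measure on $I_u$.

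\begin{definition}
Let $\mu$ be a non-zero finite positive Borel measure on $S$. We say that $\mu$ is \emph{$h$-Archimedean} if $h<\diam S$ and all admissible slabs have the same measure. We say that $\mu$ is \emph{directionally $h$-Archimedean} if $h<\min w$ and the measure of an admissible slab depends only on its direction $u$.
\end{definition}

For measures of full support, the first property implies the second (Lemma~\ref{lem:width}). In 2017, Ghomi \cite{GhMO,GhOP} asked whether a closed surface whose area measure is $h$-Archimedean for \emph{one} value of $h$ must be a sphere.

\subsection{Main results}
Our first result answers this question.

\begin{theorem}\label{thm:main1}
Let $S$ be a convex surface or a smooth closed surface. If its area measure is $h$-Archimedean for some $0<h<\diam S$, then $S$ is a round sphere.
\end{theorem}

For smooth surfaces, there is no need to compare slabs of different directions.

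\begin{theorem}\label{thm:main2}
Let $S$ be a smooth closed surface. If its area measure is directionally $h$-Archimedean for some $h$, then $S$ is a round sphere.
\end{theorem}

Both theorems rest on a statement about arbitrary measures, in which a larger class of surfaces appears.

\begin{definition}
A \emph{homoeoid} is the image of a positive multiple of the area measure of $\Sp$ under an invertible affine map. Up to a constant factor, it is the electrostatic equilibrium measure of an ellipsoid.
\end{definition}

\begin{theorem}\label{thm:main3}
Let $\mu$ be a directionally $h$-Archimedean measure on a convex surface $S$. Suppose that
\begin{itemize}
\item[$(a)$] $S$ is of class $C^2$; or
\item[$(b)$] $x-hu\notin S$ whenever $x\in S$ and $u$ is an outer unit normal to $K$ at $x$.
\end{itemize}
Then $S$ is an ellipsoid and $\mu$ is a homoeoid.
\end{theorem}

Conversely, a homoeoid is directionally $h$-Archimedean for every $h<\min w$ (Appendix~\ref{sec:examples}). So, for a measure on a convex surface of class $C^2$, the set of all $h$ for which it is directionally $h$-Archimedean satisfies a dichotomy:
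\begin{itemize}
\item it is empty; or
\item it is the whole interval $(0,\min w)$, and the measure is a homoeoid.
\end{itemize}
Two cases are not treated here: non-convex surfaces of low regularity, and the directional property on convex surfaces that satisfy neither $(a)$ nor $(b)$.

The classical converses of Archimedes' theorem, which go back to Blaschke \cite{Bl} and Stamm \cite{St}, let the distance between the planes vary. In the smooth case one can then let it tend to zero and read off the Gauss curvature from thin caps. Kim and Kim \cite{KK} obtained related characterizations from the areas of caps. With only one $h$, this limit is not available.

If $S$ encloses a ball of radius larger than $h/2$, there is a short route through potential theory. The hypothesis makes the Newtonian potential of the area measure constant inside $S$, and one can use the electrostatic characterization of spheres due to Reichel \cite{Re} and Mendez--Reichel \cite{MR}. We believe that an argument of this kind appears, for smooth surfaces, in a recent preprint of M.~Lai, which we have not been able to consult. We claim no novelty for this case (see also Remark~\ref{rem:smallh}). The main difficulty arises when $h$ is close to the diameter. Then the hypothesis only compares two thin caps on opposite sides of $S$.

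Our starting point is an idea from Fr\k{a}czek's work \cite{Fr} on resonances of oscillators with reflections. There, two resonant energy levels force a period function, which is an Abel transform, to be quasi-periodic. The function therefore continues past the ends of its domain. Inverting the transform on the continued function shows that it is constant \cite[Section~5]{Fr}. A second argument of that paper excludes linear relations between such functions because their singularities cannot cancel \cite[Section~3]{Fr}. We use both arguments, with the Radon transform in place of the Abel transform. In \cite{Fr}, constancy comes from the positivity of the inverse transform on a half-line. We have no positivity outside $K$. We use instead that the inverse transform vanishes inside a convex surface.

\subsection{Structure and main tools of the paper}
In Section~\ref{sec:waves}, we continue the projections of $\mu$ periodically and superpose them as plane waves, in the manner of John \cite{Jo}. The result is a time-periodic solution of the wave equation whose initial velocity $\nu$ vanishes inside $K$. In Section~\ref{sec:sing}, we show that the analytic singularities of $\nu$ repeat with step $h$ along straight lines. In Section~\ref{sec:criterion}, we prove that $\nu=0$ under either assumption of Theorem~\ref{thm:main3}. The tools are microlocal forms of Holmgren's theorem, which were first applied to Radon transforms by Boman and Quinto \cite{BQ}. Section~\ref{sec:area} is geometric and is the only place where the shape of caps and the curvature enter through the area measure. There we verify $(b)$ for convex surfaces, and we prove that smooth surfaces with the directional property are convex. The main theorems are deduced in Section~\ref{sec:proofs}.

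\section{From slabs to periodic waves}\label{sec:waves}
Denote by $\mu_u$ the image of $\mu$ under $x\mapsto x\cdot u$.

\begin{lemma}\label{lem:width}
If $\mu$ is $h$-Archimedean and $\supp\mu=S$, then $\mu$ is directionally $h$-Archimedean.
\end{lemma}

\begin{proof}
We have to show that $\min w>h$. Otherwise, since $\max w>h$, some direction has width exactly $h$. The admissible slab in that direction contains $S$, so every admissible slab has measure $\mu(S)$. But if $w(u)>h$, then the admissible slab $\{p(u)-h\leq x\cdot u\leq p(u)\}$ misses a non-empty relatively open subset of $S$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:per}
If $\mu$ is directionally $h$-Archimedean, then $\mu_u(E+h)=\mu_u(E)$ for every $u$ and every Borel set $E$ such that $E$ and $E+h$ are contained in $I_u$.
\end{lemma}

\begin{proof}
For $-p(-u)<t<t'<p(u)-h$, we have
\[
0=\mu_u([t,t+h])-\mu_u([t',t'+h])=\mu_u([t,t'))-\mu_u((t+h,t'+h]).
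\]
So the claim holds for all intervals whose endpoints avoid a countable set, and hence for all Borel sets.
\end{proof}

From now until the end of Section~\ref{sec:criterion}, \emph{$\mu$ is a directionally $h$-Archimedean measure on a convex surface $S=\partial K$.}

The interval $I_u$ is longer than $h$. By Lemma~\ref{lem:per}, there is a unique $h$-periodic measure $\widetilde\mu_u$ on $\R$ that agrees with $\mu_u$ on $I_u$. To see how it depends on $u$, put
\[
\chi_0(u,s)=\dist(s,\R\setminus I_u),\qquad \chi(u,s)=\frac{\chi_0(u,s)}{\sum_{k\in\Z}\chi_0(u,s+kh)}.
\]
The function $\chi$ is continuous, vanishes for $s\notin I_u$, and its translates by $h\Z$ sum to one. Hence, for $\phi\in C_c(\R)$,
\[
\int\phi\,d\widetilde\mu_u=\int_S\chi(u,x\cdot u)\sum_{k\in\Z}\phi(x\cdot u+kh)\,d\mu(x).
\]
In particular, $u\mapsto\widetilde\mu_u$ is weakly continuous. The Fourier coefficients of $\widetilde\mu_u$ are
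\begin{equation}\label{eq:ak}
a_k(u)=\frac1h\int_S\chi(u,x\cdot u)\,e^{-2\pi ik\,x\cdot u/h}\,d\mu(x).
\end{equation}
They are continuous in $u$ and bounded uniformly in $k$.

Consider the measures $\Lambda=du\,d\mu_u(s)$ and $\widetilde\Lambda=du\,d\widetilde\mu_u(s)$ on $\Sp\times\R$, where $du$ is the area measure of $\Sp$. Both are invariant under $(u,s)\mapsto(-u,-s)$, and they coincide on the open set
\[
\mathcal I=\{(u,s):s\in I_u\}.
\]
For a locally finite signed measure $B$ on $\Sp\times\R$, define a distribution $U_B$ on $\R^3\times\R$ by
\[
\langle U_B,\psi\rangle=\int\Big(\int_{\R^3}\psi(x,s-x\cdot u)\,dx\Big)dB(u,s).
\]
In other words, $U_B$ is obtained by pulling $B$ back under the submersion
\begin{equation}\label{eq:Phi}
\Phi(x,t,u)=(u,x\cdot u+t)
\end{equation}
and integrating over $u\in\Sp$. It is a superposition of plane waves, so $(\partial_t^2-\Delta_x)U_B=0$. Recall that a distributional solution of the wave equation is a smooth function of $t$ with values in $\mathcal D'(\R^3)$, and is determined by its Cauchy data. We put
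\[
W=\partial_tU_{\widetilde\Lambda},\qquad \nu=\partial_tW|_{t=0}.
\]

\begin{lemma}\label{lem:wave}
The following hold:
\begin{itemize}
\item[$(i)$] $W$ is a solution of the wave equation which is odd and $h$-periodic in $t$;
\item[$(ii)$] $\partial_tU_\Lambda=0$ on the open set $\{(x,t):|t|<\dist(x,S)\}$;
\item[$(iii)$] $\nu=0$ on $\Int K$.
\end{itemize}
\end{lemma}

\begin{proof}
Part $(i)$ follows from the symmetry and the periodicity of $\widetilde\Lambda$.

For $y\neq x$, Archimedes' theorem says that the image of $du$ under $u\mapsto(y-x)\cdot u$ has the constant density $2\pi/|y-x|$ on $[-|y-x|,|y-x|]$. Therefore,
\begin{align*}
\langle U_\Lambda,\psi\rangle&=\int_S\int_{\R^3}\int_{\Sp}\psi(x,(y-x)\cdot u)\,du\,dx\,d\mu(y)\\
&=\int_S\int_{\R^3}\frac{2\pi}{|y-x|}\int_{-|y-x|}^{|y-x|}\psi(x,t)\,dt\,dx\,d\mu(y).
\end{align*}
On the set in $(ii)$, this gives $U_\Lambda(x,t)=2\pi\int|y-x|^{-1}d\mu(y)$, which does not depend on $t$.

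If $x\in\Int K$ and $|t|<\dist(x,S)$, then $x\cdot u+t\in I_u$ for every $u$. So $U_{\widetilde\Lambda}=U_\Lambda$ on this open set. By $(ii)$, $W$ vanishes there, which gives $(iii)$.
\end{proof}

The next proposition reduces Theorem~\ref{thm:main3} to the vanishing of $\nu$.

\begin{proposition}\label{prop:homoeoid}
If $\nu=0$, then $S$ is an ellipsoid and $\mu$ is a homoeoid.
\end{proposition}

\begin{proof}
As $W$ is odd in $t$, both of its Cauchy data vanish, so $W=0$. In the sense of distributions,
\begin{equation}\label{eq:fourier}
U_{\widetilde\Lambda}(x,t)=\sum_{k\in\Z}e^{2\pi ikt/h}\int_{\Sp}a_k(u)\,e^{2\pi ik\,x\cdot u/h}\,du.
\end{equation}
Hence, for $k\neq0$, the Fourier transform of the measure $a_k(u)\,du$ vanishes on $\R^3$. By \eqref{eq:ak}, $a_k$ is continuous, so $a_k=0$. Thus, for every $u$, the restriction of $\mu_u$ to $I_u$ is a multiple of Lebesgue measure.

In particular, every plane that meets $\Int K$ is $\mu$-null. Every line lies in such a plane, so it is null as well. Two distinct planes have at most a line in common. Therefore, at most countably many supporting planes have positive measure.

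Normalize $\mu$ to be a probability measure, with barycenter $b$ and covariance matrix $Q$. For all but countably many $u$, the measure $\mu_u$ is the uniform distribution on $I_u$. Its mean and variance give
\[
b\cdot u=\frac{p(u)-p(-u)}2,\qquad u\cdot Qu=\frac{w(u)^2}{12}.
\]
By continuity, these identities hold for all $u$. So $M=(3Q)^{1/2}$ is invertible and $p(u)=b\cdot u+|Mu|$, that is, $S=b+M\Sp$. By Archimedes' theorem, the image of the normalized area of $\Sp$ under $z\mapsto b+Mz$ also projects to the uniform distribution on each $I_u$. Its Fourier transform agrees with that of $\mu$ on a dense set, so the two measures are equal.
\end{proof}

\begin{remark}\label{rem:smallh}
Suppose that $K$ contains a ball of radius larger than $h/2$. By the proof of Lemma~\ref{lem:wave}, near its center $W$ vanishes during a full period, and so at all times. The integrals in \eqref{eq:fourier} are analytic in $x$, so $W=0$. The next two sections are needed only when $K$ contains no such ball.
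\end{remark}

\section{Properties of the singularities of $\nu$}\label{sec:sing}
We write $\WF(f)$ for the analytic wave front set of a distribution $f$. We use the following results. For (H1)--(H4), see \cite[Sections~8.4--8.6]{Ho}. For (H5), which is Kashiwara's watermelon theorem, see \cite[Section~9.6]{Ho}.

\begin{itemize}
\item[(H1)] $\WF(f)$ is a closed conic set of non-zero covectors based in $\supp f$. It is not enlarged by differentiation, and it is empty if and only if $f$ is real analytic.
\item[(H2)] Let $\Psi$ be an analytic map such that $\Psi^*$ annihilates no covector of $\WF(f)$. Then $\WF(\Psi^*f)\subset\Psi^*\WF(f)$. If $g(x)=\int f(x,y)\,dy$ and the projection $(x,y)\mapsto x$ is proper on $\supp f$, then $(x,\xi)\in\WF(g)$ implies $(x,y;\xi,0)\in\WF(f)$ for some $y$. If $(x,y;\xi,\eta)\in\WF(f\otimes g)$ and $\xi\neq0$, then $(x,\xi)\in\WF(f)$.
\item[(H3)] If $f$ solves the wave equation on $\R^3\times\R$ and $(x,t;\xi,\tau)\in\WF(f)$, then $|\xi|=|\tau|$, and $(x-s\xi,t+s\tau;\xi,\tau)\in\WF(f)$ for all $s\in\R$.
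\item[(H4)] Let $f$ vanish in an open ball. Let $x$ be a boundary point of the ball and $n$ a unit normal to the ball at $x$. If $x\in\supp f$, then $(x,n)\in\WF(f)$.
\item[(H5)] For $f$, $x$, $n$ as in (H4), if $(x,\xi)\in\WF(f)$, then $(x,\xi+sn)\in\WF(f)$ for all $s\in\R$ with $\xi+sn\neq0$.
\end{itemize}

Put
\[
\Sigma=\{(x,u)\in\R^3\times\Sp:(x,u)\in\WF(\nu)\}.
\]

\begin{definition}
A pair $(x,u)\in\R^3\times\Sp$ is \emph{secant} if $x\cdot u\in I_u$. It is \emph{normal} if $x\in S$ and $x\cdot u=p(u)$.
\end{definition}

Secant pairs form an open set, and normal pairs form a compact set. Since $w>h$,
\begin{equation}\label{eq:normalsecant}
(x,u)\text{ is normal}\quad\Longrightarrow\quad(x-hu,u)\text{ is secant.}
\end{equation}

\begin{lemma}\label{lem:nuW}
We have $(x,u)\in\Sigma$ if and only if $(x,0;u,1)\in\WF(W)$.
\end{lemma}

\begin{proof}
Let $(x,u)\in\Sigma$. By (H3), we can apply (H2) to the restriction of $\partial_tW$ to $\{t=0\}$. It gives $(x,0;u,\tau)\in\WF(W)$ for $\tau=1$ or $\tau=-1$. As $W$ is odd in $t$, this holds for both signs.

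Conversely, by Kirchhoff's formula, $W=(\nu\otimes\delta_0)*E$, where $E$ is a distribution supported in the cone $\{|x|=|t|\}$. A convolution is a tensor product followed by a linear change of variables and an integration. So if $(x,0;u,1)\in\WF(W)$, then (H2) provides a point $(z,t)\in\supp E$ with
\[
(x-z,-t;u,1)\in\WF(\nu\otimes\delta_0).
\]
This forces $t=0$, and then $z=0$. Using (H2) again, we get $(x,u)\in\WF(\nu)$.
\end{proof}

\begin{proposition}\label{prop:Sigma}
The closed set $\Sigma$ has the following properties:
\begin{itemize}
\item[$(i)$] $(x,u)\in\Sigma$ if and only if $(x-hu,u)\in\Sigma$;
\item[$(ii)$] if $(x,u)\in\Sigma$ is secant, then $x\in S$;
\item[$(iii)$] if $\Sigma$ contains no secant pair, then $\nu=0$.
\end{itemize}
\end{proposition}

\begin{proof}
$(i)$ By (H3), the covector $(x,0;u,1)$ belongs to $\WF(W)$ if and only if $(x-hu,h;u,1)$ does. By periodicity, the latter can be replaced by $(x-hu,0;u,1)$. Now apply Lemma~\ref{lem:nuW}.

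$(ii)$ Let $B=\widetilde\Lambda-\Lambda$. Take a covector at $\Phi(x,t,v)$ with $ds$-component $\sigma$. By \eqref{eq:Phi}, the $(dx,dt)$-components of its pull-back are $(\sigma v,\sigma)$. Hence, by (H2),
\[
(x,0;u,1)\in\WF(U_B)\quad\Longrightarrow\quad(u,x\cdot u)\in\supp B.
\]
The measure $B$ vanishes on $\mathcal I$. So, for a secant pair $(x,u)$, we have $(x,0;u,1)\notin\WF(\partial_tU_B)$. If moreover $x\notin S$, then $W=\partial_tU_B$ near $(x,0)$, by Lemma~\ref{lem:wave}$(ii)$. Lemma~\ref{lem:nuW} then gives $(x,u)\notin\Sigma$.

$(iii)$ Since $w(u)>h$, for every $(x,u)$ there is $k\in\Z$ such that $(x+khu,u)$ is secant. By $(i)$, the set $\Sigma$ is empty. Thus $\nu$ is analytic on $\R^3$. It vanishes on $\Int K$, so it is zero.
\end{proof}

\section{Two criteria for the vanishing of $\nu$}\label{sec:criterion}
We treat the two assumptions of Theorem~\ref{thm:main3} separately.

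\subsection{Arbitrary convex surfaces}
Here we first show that $\nu$ vanishes slightly beyond $S$.

\begin{proposition}\label{prop:rough}
If $x-hu\notin S$ for every normal pair $(x,u)$, then $\nu=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:normalsecant} and parts $(i)$ and $(ii)$ of Proposition~\ref{prop:Sigma}, the set $\Sigma$ contains no normal pair. We claim that $T=\supp\nu$ is disjoint from $K$.

Suppose that $T\cap K\neq\emptyset$, and place the origin in $\Int K$. Let $K_j$ be the closed $1/j$-neighborhood of $K$, and let $\lambda_j$ be the smallest $\lambda>0$ such that $\lambda K_j$ meets $T$. Then $\lambda_j\leq1$. For every $\lambda<1$, we have $\lambda K_j\subset\Int K$ when $j$ is large. Since $T\cap\Int K=\emptyset$, it follows that $\lambda_j\to1$.

Choose $x_j\in T\cap\lambda_jK_j$. The interior of $\lambda_jK_j$ does not meet $T$, so $x_j$ is a boundary point. Hence $x_j=\lambda_j(y_j+u_j/j)$ for some normal pair $(y_j,u_j)$. The open ball with center $\lambda_jy_j$ and radius $\lambda_j/j$ lies in the interior of $\lambda_jK_j$, so $\nu$ vanishes in it. By (H4), $(x_j,u_j)\in\Sigma$. As $x_j-y_j\to0$, a subsequence converges to a normal pair in $\Sigma$. This contradiction proves the claim.

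If $(x,u)\in\Sigma$ were secant, then $x\in T\cap S$ by Proposition~\ref{prop:Sigma}$(ii)$. So there is no such pair, and $\nu=0$ by Proposition~\ref{prop:Sigma}$(iii)$.
\end{proof}

\subsection{Convex surfaces of class $C^2$}
Here we show that a singularity of $\nu$ would force $S$ to contain too many circular arcs of radius $h$. Let $n(y)$ be the outer unit normal at $y\in S$. A pair $(y,u)$ with $y\in S$ is secant if and only if $u\neq\pm n(y)$. Every $y\in S$ lies on the boundary of a ball contained in $K$, so (H5) applies to $\nu$ at $y$ with $n=n(y)$.

\begin{proposition}\label{prop:C2}
If $S$ is of class $C^2$, then $\nu=0$.
\end{proposition}

\begin{proof}
Suppose that $\nu\neq0$. By Proposition~\ref{prop:Sigma}, there is a secant pair $(y,u)\in\Sigma$, and $y\in S$. Choose an orthonormal basis $(n,e,b)$ such that $n=n(y)$, $u\cdot b=0$ and $u\cdot e>0$. Put
\[
v_\theta=n\cos\theta+e\sin\theta,\qquad z_\theta=y-hv_\theta.
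\]

\noindent\textbf{Step 1.} By (H5), $(y,v_\theta)\in\Sigma$ for all $0<\theta<\pi$. By Proposition~\ref{prop:Sigma}$(i)$, also $(z_\theta,v_\theta)\in\Sigma$. The pair $(z_0,v_0)$ is secant by \eqref{eq:normalsecant}. So there is $\theta_0\in(0,\pi)$ such that $(z_\theta,v_\theta)$ is secant for $0<\theta<\theta_0$. For these $\theta$, Proposition~\ref{prop:Sigma}$(ii)$ gives $z_\theta\in S$.

\medskip
\noindent\textbf{Step 2.} Fix $\theta\in(0,\theta_0)$. The arc found in Step~1 lies in $S$, so $n(z_\theta)$ is orthogonal to $dv_\theta/d\theta$. Thus $n(z_\theta)$ belongs to the plane spanned by $v_\theta$ and $b$. It is not parallel to $v_\theta$, because $(z_\theta,v_\theta)$ is secant. Put
\[
v_{\theta,\varphi}=v_\theta\cos\varphi+b\sin\varphi,\qquad c_\theta(\varphi)=z_\theta+hv_{\theta,\varphi}.
\]
By (H5) at $z_\theta$, we have $(z_\theta,v_{\theta,\varphi})\in\Sigma$ for small $|\varphi|$. Hence $(c_\theta(\varphi),v_{\theta,\varphi})\in\Sigma$. For $\varphi=0$ this is the secant pair $(y,v_\theta)$. So it is secant for all small $|\varphi|$, and then $c_\theta(\varphi)\in S$.

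\medskip
\noindent\textbf{Step 3.} For every $\theta\in(0,\theta_0)$, we have found a circular arc in $S$ through $y$ with unit tangent $b$ and curvature vector $-v_\theta/h$. By Meusnier's theorem, the normal curvature of $S$ at $y$ in the direction $b$ equals $(v_\theta\cdot n)/h=(\cos\theta)/h$. This cannot hold for two different values of $\theta$.
\end{proof}

\section{On the area measure}\label{sec:area}
In this section, $\mu$ is the area measure of $S$.

\subsection{Caps of equal area}
The next lemma verifies assumption $(b)$ of Theorem~\ref{thm:main3}. Apart from Lemma~\ref{lem:width}, it is the only step in which slabs of different directions are compared.

\begin{lemma}\label{lem:chord}
Let $S$ be a convex surface whose area measure is $h$-Archimedean. Then $x-hu\in\Int K$ for every normal pair $(x,u)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:width}, $w>h$. So all the caps
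\[
C_v=\{z\in S:z\cdot v\geq p(v)-h\},\qquad v\in\Sp,
\]
have the same area $c$. Put $y=x-hu$ and $s(z)=(z-y)\cdot u$. Then $C_u=S\cap\{s\geq0\}$, and the plane $P=\{s=0\}$ meets $\Int K$.

Suppose that $y\notin\Int K$. Then there is a unit vector $e\perp u$ such that $g(z)=(z-y)\cdot e$ is non-positive on $K\cap P$. Use cylindrical coordinates $(r,\phi,s)$ whose axis is parallel to $u$ and passes through a point of $P\cap\Int K$. For small $s_0>0$, the band $S\cap\{|s|\leq s_0\}$ is the graph of a positive Lipschitz function $r(\phi,s)$. On this band, area is comparable to $d\phi\,ds$ and $g$ is a Lipschitz function of $(\phi,s)$. Moreover, $g(\phi,0)\leq0$, and $g(\cdot,0)$ is not identically zero. After decreasing $s_0$, we can find $L,\eta>0$ and an arc $J$ such that
\begin{equation}\label{eq:g}
g\leq L|s|\ \text{ on the band},\qquad g\leq-2\eta\ \text{ on }J\times[-s_0,s_0].
\end{equation}

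Now tilt the direction: let $v=(u+\vep e)/\sqrt{1+\vep^2}$ with $\vep>0$ small. If $z\in C_v$, then $z\cdot v\geq x\cdot v-h$. Hence
\[
(z-y)\cdot(u+\vep e)\geq h-h\sqrt{1+\vep^2}\geq-h\vep^2.
\]
Thus $C_v$ is contained in $E_\vep=S\cap\{s+\vep g\geq-h\vep^2\}$.

On $E_\vep\setminus C_u$, we have $0<-s\leq\vep g+h\vep^2$. As $g$ is bounded, $s=O(\vep)$. The first inequality in \eqref{eq:g} improves this to $s=O(\vep^2)$. So $\mu(E_\vep\setminus C_u)=O(\vep^2)$. On $J\times[0,\eta\vep]$, we have $s+\vep g\leq-\eta\vep<-h\vep^2$. So $\mu(C_u\setminus E_\vep)\geq c_1\vep$ for some $c_1>0$. Altogether,
\[
c=\mu(C_v)\leq\mu(E_\vep)\leq c-c_1\vep+O(\vep^2),
\]
which is false for small $\vep$.
\end{proof}

\subsection{Singularities of the projections}
For the rest of this section, $S$ is a smooth closed surface whose area measure is directionally $h$-Archimedean. Let $\widehat S$ be the set of pairs $(x,u)$ such that $x\in S$ and $u$ is one of the two unit normals at $x$. This is a compact double cover of $S$. Let $\kappa_1,\kappa_2$ be the eigenvalues of the differential of the Gauss map $(x,u)\mapsto u$. With this convention, the Hessian at $x$ of the height function $z\mapsto z\cdot u$ on $S$ has eigenvalues $-\kappa_1,-\kappa_2$. Put $H=\kappa_1+\kappa_2$ and $G=\kappa_1\kappa_2$, and consider the open set
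\[
\Omega=\{(x,u)\in\widehat S:\ x\cdot u\in I_u\ \text{ and }\ x\cdot u-h\in I_u\}.
\]

Suppose that the height function in the direction $u$ is a Morse function with distinct critical values. By the coarea formula, $\mu_u$ has a density $A_u$ which is continuous at all regular values. Let $t_0$ be the value at a critical point $x$. By the Morse lemma,
\begin{equation}\label{eq:morse}
\begin{aligned}
A_u(t_0^+)-A_u(t_0^-)&=-2\pi G^{-1/2}&&\text{if $x$ is a local maximum},\\
A_u(t_0^+)-A_u(t_0^-)&=2\pi G^{-1/2}&&\text{if $x$ is a local minimum},\\
A_u(t)&\sim2|G|^{-1/2}\log\tfrac1{|t-t_0|}&&\text{as $t\to t_0$, if $x$ is a saddle}.
\end{aligned}
\end{equation}
So the singularity of $A_u$ at $t_0$ determines both the type of the critical point and the value of $G$.

\begin{lemma}\label{lem:match}
At every point of $\Omega$ with $G\neq0$, we have $G<0$ and $H=hG$.
\end{lemma}

\begin{proof}
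Near such a point, the Gauss map is a local diffeomorphism and the sign of $G$ is constant. So it is enough to prove the claim for pairs $(x,u)$ with $u$ in a dense subset of $\Sp$.

By Sard's theorem, the regular values of the Gauss map form an open dense set. Over a small disc of regular values, the critical points of the height function are distinct smooth maps $x_1(u),\ldots,x_N(u)$. Let $t_i(u)=x_i(u)\cdot u$, extended to be positively homogeneous of degree one. The derivative of $x_i$ takes values in $u^\perp$, so $\nabla t_i=x_i$. In particular, the closed sets $\{t_i=t_j\}$, $i\neq j$, are nowhere dense in the disc. Take $u$ outside these sets and outside the boundaries of the closed sets $\{t_i-t_j=h\}$. Such $u$ are dense.

Suppose that $(x_i(u),u)\in\Omega$. By Lemma~\ref{lem:per}, $A_u(t)=A_u(t-h)$ for $t\neq t_i(u)$ close to $t_i(u)$. By \eqref{eq:morse}, $t_i(u)-h=t_j(u)$ for some $j$, and the critical points $x_i(u)$ and $x_j(u)$ have the same type and the same value of $G$.

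By the choice of $u$, we have $t_j(v)=t_i(v)-h|v|$ for all $v$ near $u$. Taking gradients, we get $x_j(v)=x_i(v)-hv$ for unit vectors $v$ near $u$. Let $R_1,R_2$ be the eigenvalues of $dx_i(u)$, that is, the reciprocals of the principal curvatures at $x_i(u)$. The corresponding numbers at $x_j(u)$ are $R_1-h$ and $R_2-h$. Equality of the values of $G$ gives
\[
R_1R_2=(R_1-h)(R_2-h),\qquad\text{that is,}\qquad R_1+R_2=h.
\]
This is the identity $H=hG$. If both points were local maxima, then $R_1,R_2>h$. If both were local minima, then $R_1,R_2<0$. Neither is compatible with $R_1+R_2=h$, so $G<0$.
\end{proof}

\begin{lemma}\label{lem:weingarten}
We have $G\leq0$ and $H=hG$ everywhere on $\Omega$.
\end{lemma}

\begin{proof}
The inequality follows from Lemma~\ref{lem:match}. Suppose that the open set $\Omega'=\Omega\cap\{H\neq hG\}$ is not empty. By Lemma~\ref{lem:match}, $G=0$ on $\Omega'$, and hence $H\neq0$ there.

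On a piece of surface with $G=0$ and $H\neq0$, the kernel of the differential of the Gauss map is a smooth line field. Its integral curves are straight segments, along which the normal is constant and $1/H$ is an affine function of arc length; see \cite{Ma} or \cite[Section~5-8]{dC}. Take a maximal integral curve in $\Omega'$. It is a bounded open segment, so it has an endpoint in $\widehat S$.

Both $u$ and $x\cdot u$ are constant along the segment, so the endpoint belongs to $\Omega$. At the endpoint, $G=0$ by continuity, and $H\neq0$ because $1/H$ is bounded on the segment. So the endpoint belongs to $\Omega'$ and the integral curve can be continued. This contradicts maximality.
\end{proof}

\begin{proposition}\label{prop:convex}
The surface $S$ is convex.
\end{proposition}

\begin{proof}
The set $C=S\cap\partial K$ is closed and non-empty. Suppose that $C\neq S$. As $S$ is connected, $C$ has a boundary point in $S$. In a chart around it, take a nearby point of $S\setminus C$ and the largest open disc centered at that point which misses $C$. The boundary of this disc contains a point $x_0\in C$.

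Let $u_0$ be the outer normal of a supporting plane of $K$ at $x_0$. This plane is tangent to $S$. Near $x_0$, write $S$ as a graph $\{x_0+\xi+f(\xi)u_0\}$, where $\xi\in u_0^\perp$. Then
\[
f\leq0,\qquad f(0)=0,\qquad\nabla f(0)=0.
\]
By the choice of $x_0$, there are arbitrarily small open round discs $D\subset u_0^\perp$ with $0\in\partial D$ over which the graph misses $C$. In particular, $f<0$ on $D$.

Orient the graph by the normal $u$ close to $u_0$. At a point $x$ over $D$, we have $x\cdot u<p(u)$, since $x\notin\partial K$. If $D$ is small, then also $x\cdot u-h>-p(-u)$, since this holds at $(x_0,u_0)$. So $(x,u)\in\Omega$, and Lemma~\ref{lem:weingarten} gives $G\leq0$ and $H=hG$ over the closure of $D$. At $x_0$, both principal curvatures are non-negative. Hence $G=0$ and $H=0$ there, so $D^2f(0)=0$.

Let $\mathbf g$ be the matrix of the first fundamental form. The shape operator is
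\[
\mathbf L=-(1+|\nabla f|^2)^{-1/2}\,\mathbf g^{-1}D^2f.
\]
We have $H-hG=\tr\big((I-\tfrac h2\adj\mathbf L)\mathbf L\big)$, where $\adj$ denotes the adjugate matrix. Therefore,
\[
\tr(\mathbf a\,D^2f)=0\quad\text{on }D,
\]
where $\mathbf a$ is the symmetric part of $(I-\tfrac h2\adj\mathbf L)\mathbf g^{-1}$. The matrix $\mathbf a$ is continuous and $\mathbf a(0)=I$. So, for small $D$, this is a uniformly elliptic linear equation for $f$. As $f<0=f(0)$ on $D$, Hopf's boundary point lemma \cite[Lemma~3.4]{GT} shows that the outer normal derivative of $f$ at $0$ is positive. This contradicts $\nabla f(0)=0$.

Thus $S\subset\partial K$. Since $w>0$, the set $K$ has non-empty interior, so $\partial K$ is a topological sphere. The subset $S$ is closed in $\partial K$, and it is open by invariance of domain. Hence $S=\partial K$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

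\begin{proof}[Proof of Theorem~\ref{thm:main3}]
We have $\nu=0$, by Proposition~\ref{prop:C2} in case $(a)$ and by Proposition~\ref{prop:rough} in case $(b)$. Now apply Proposition~\ref{prop:homoeoid}.
\end{proof}

\begin{lemma}\label{lem:sphere}
If the area measure of a surface $S$ is a homoeoid, then $S$ is a round sphere.
\end{lemma}

\begin{proof}
Write the homoeoid as the image of a multiple of the area of $\Sp$ under $z\mapsto b+Mz$. By the polar decomposition, we can take $M$ symmetric and positive definite. The area Jacobian of this map at $z\in\Sp$ is $\det M\cdot|M^{-1}z|$. By assumption it is constant, so $M$ is a multiple of the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
By Proposition~\ref{prop:convex}, $S$ is a smooth convex surface. By Theorem~\ref{thm:main3}$(a)$, its area measure is a homoeoid. Lemma~\ref{lem:sphere} completes the proof.
\end{proof}

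\begin{proof}[Proof of Theorem~\ref{thm:main1}]
By Lemma~\ref{lem:width}, the area measure is directionally $h$-Archimedean. If $S$ is a smooth closed surface, apply Theorem~\ref{thm:main2}. If $S$ is a convex surface, then Lemma~\ref{lem:chord} shows that assumption $(b)$ of Theorem~\ref{thm:main3} holds. So the area measure is a homoeoid, and $S$ is a round sphere by Lemma~\ref{lem:sphere}.
\end{proof}

\appendix
\section{Examples of Archimedean measures outside spheres}\label{sec:examples}
We first check that every homoeoid occurs in Theorem~\ref{thm:main3}. Let $\mu$ be the image of a multiple of the area of $\Sp$ under $z\mapsto b+Mz$. We have $(b+Mz)\cdot u=b\cdot u+z\cdot M^Tu$. By Archimedes' theorem, $\mu_u$ is uniform on $I_u$. So, for every $h<\min w$, each admissible slab in the direction $u$ has measure
\[
\frac{h\,\mu(S)}{w(u)}.
\]
Thus $\mu$ is directionally $h$-Archimedean. It is $h$-Archimedean only if the ellipsoid has constant width, that is, only if it is a sphere.

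Next, connectedness cannot be dropped from Theorems~\ref{thm:main1} and~\ref{thm:main2}. Let $1<h<2$, let $S'$ be any smooth closed surface in the ball $\{|x|<h-1\}$, and put $S=\Sp\cup S'$. Both boundary planes of the slab $\{t\leq x\cdot u\leq t+h\}$ meet $S$ exactly when $-1\leq t\leq1-h$. Each such slab contains $S'$. So the area of $S$ in the slab is always $2\pi h$ plus the area of $S'$.

\begin{thebibliography}{99}

\bibitem{Bl} W.~Blaschke, \emph{Vorlesungen \"uber Differentialgeometrie I}, Springer, Berlin, 1921.

\bibitem{BQ} J.~Boman, E.T.~Quinto, \emph{Support theorems for real-analytic Radon transforms}, Duke Math. J. \textbf{55} (1987), 943--948.

\bibitem{dC} M.P.~do Carmo, \emph{Differential geometry of curves and surfaces}, Prentice-Hall, Englewood Cliffs, 1976.

\bibitem{Fr} K.~Fr\k{a}czek, \emph{On resonant energy sets for Hamiltonian systems with reflections}, arXiv:2405.14464.

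\bibitem{GhMO} M.~Ghomi, \emph{Converse of the Archimedean property of the sphere}, question on MathOverflow, 2017.

\bibitem{GhOP} M.~Ghomi, \emph{Open problems in geometry of curves and surfaces}, manuscript.

\bibitem{GT} D.~Gilbarg, N.S.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, Berlin, 1983.

\bibitem{Ho} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, Berlin, 1990.

\bibitem{Jo} F.~John, \emph{Plane waves and spherical means applied to partial differential equations}, Interscience, New York, 1955.

\bibitem{KK} D.-S.~Kim, Y.H.~Kim, \emph{Some characterizations of spheres and elliptic paraboloids}, Linear Algebra Appl. \textbf{437} (2012), 113--120.

\bibitem{Ma} W.S.~Massey, \emph{Surfaces of Gaussian curvature zero in Euclidean $3$-space}, T\^ohoku Math. J. \textbf{14} (1962), 73--79.

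\bibitem{MR} O.~Mendez, W.~Reichel, \emph{Electrostatic characterization of spheres}, Forum Math. \textbf{12} (2000), 223--245.

\bibitem{Re} W.~Reichel, \emph{Radial symmetry for elliptic boundary-value problems on exterior domains}, Arch. Rational Mech. Anal. \textbf{137} (1997), 381--394.

\bibitem{St} O.~Stamm, \emph{Umkehrung eines Satzes von Archimedes \"uber die Kugel}, Abh. Math. Sem. Univ. Hamburg \textbf{17} (1951), 112--132.

\end{thebibliography}

\end{document}
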